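\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\Av}{\mathbf A}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\bias}{bias}

\title{\bfseries Density and partition regularity of products and polynomial sums in the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
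\maketitle

\begin{abstract}
\noindent We show that $\N$ carries a finitely additive density for which every set of positive density contains $\{x,y,xy,x+P_1(y),\dots,x+P_r(y)\}$, for any polynomials $P_i$ with zero constant term. The same holds with any number of variables and all their subset products. This gives a polynomial extension of Hindman's finite sums and products conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

Hindman \cite{Hin} asked whether every finite coloring of $\N$ has a color class containing all subset sums and subset products of some $m$-element set. For $m=2$ this is the pattern $\{x,y,x+y,xy\}$. Moreira \cite{Mor} obtained $\{x,x+y,xy\}$. His theorem allows any finite number of polynomial shifts $x+P(y)$, but it does not control the color of $y$. Over $\Q$, Hindman's question was answered by Bowen and Sabok \cite{BS} for $m=2$ and by Alweiss \cite{Alw} in general. For colorings of $\N$ with two colors, Alweiss, Bowen and Sabok \cite{ABS} found $\{x,y,xy,x+y,\dots,x+ky\}$. A recent preprint of OpenAI \cite{OAI} proves Hindman's conjecture in $\N$. The additive expressions in that theorem are the subset sums.

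The density side of the problem was opened by Richter \cite{Ric}. Richter and Tsinas \cite{RT} then constructed, for each $k$ and $s$, a subadditive density whose sets of positive density contain $\{x,x+P(y),xy^s\}$ whenever $P$ has degree $k$ and $P(0)=0$.

In this paper we obtain the variables, their products and arbitrarily many polynomial shifts in one configuration, with one density for all degrees.

\subsection{Statement of main results}

A \emph{polynomial system} is a list $\cP=(\cP_2,\dots,\cP_m)$, where $\cP_j\subseteq\Q[x_1,\dots,x_{j-1}]$ is a finite set of non-zero polynomials with zero constant term. For $x\in\N^m$ put
\[
\mathcal C_\cP(x)=\Big\{\prod_{j\in S}x_j:\emptyset\ne S\subseteq[m]\Big\}\cup\big\{x_j+P(x_1,\dots,x_{j-1}):2\le j\le m,\ P\in\cP_j\big\}.
\]
To count configurations, fix a non-principal ultrafilter $\cU$ on $\N$ and define the logarithmic mean
\begin{equation}\label{eq:lambda}
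\lambda(f)=\lim_{N\to\cU}\frac1{\zeta(\sigma_N)}\sum_{n\ge1}\frac{f(n)}{n^{\sigma_N}},\qquad \sigma_N=1+\frac1{N!}.
\end{equation}
For $\Omega\subseteq\N^m$ let $\lambda^m(\Omega)=\lambda_{x_1}\cdots\lambda_{x_m}1_\Omega(x)$, where the mean in $x_m$ is taken first. A \emph{finitely additive density} is a finitely additive probability measure on all subsets of $\N$.

\begin{theorem}\label{thm:main}
There is a finitely additive density $d$ on $\N$ such that, for every $E\subseteq\N$ with $d(E)>0$ and every polynomial system $\cP$,
\begin{equation}\label{eq:rich}
\lambda^m\big(\{x\in\N^m:\mathcal C_\cP(x)\subseteq E\}\big)>0.
\end{equation}
In particular, for any $P_1,\dots,P_r\in\Q[y]$ vanishing at $0$ there are arbitrarily large $x>y$ with
\[
\{x,\ y,\ xy,\ x+P_1(y),\ \dots,\ x+P_r(y)\}\subseteq E.
\]
\end{theorem}

Finite sets are $\lambda$-null, so each $x_j$ can be taken larger than any prescribed function of its predecessors. Theorem~\ref{thm:main} is equivalent to the following coloring theorem, which carries all the difficulty.

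\begin{theorem}\label{thm:color}
For every polynomial system $\cP$, every finite coloring of $\N$ has a color class $E$ satisfying \eqref{eq:rich}.
\end{theorem}

If $\cP_j$ consists of the non-empty subset sums of $x_1,\dots,x_{j-1}$, we recover the main theorem of \cite{OAI}. To our knowledge, already the partition regularity in $\N$ of
\[
\{x,y,xy,x+y^2\}\qquad\text{and}\qquad\{x,y,xy,x+y,x+2y\}
\]
is new. Without the products, such configurations belong to the polynomial Deuber theorem of Bergelson, Johnson and Moreira \cite{BJM}.

Theorem~\ref{thm:main} strengthens the case $s=1$ of \cite[Theorem~1.1]{RT}. For general $s$ we have the following complement, in which the density again depends on no parameter.

\begin{theorem}\label{thm:powers}
There is a finitely additive, dilation-invariant density $d'$ on $\N$ such that, for all $s\in\N$ and all $P_1,\dots,P_r\in\Q[y]$ vanishing at $0$, every $E$ with $d'(E)>0$ contains $\{x,xy^s,x+P_1(y),\dots,x+P_r(y)\}$ with $x>y^s$ and $y$ arbitrarily large.
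\end{theorem}

This is a much softer result, obtained from Moreira's argument and compactness; compare \cite{Bow}. For $s\ge2$ we do not know whether $y$ can be added to the configuration. None of our arguments is quantitative.

The proof of Theorem~\ref{thm:color} uses no result of \cite{OAI}, but it shares the architecture of that paper, and the following ideas appear there first: chains of blocks (building on \cite{Alw}), divisor weights, nilsequence models for the colors, the removal of products by prime substitutions, and the use of concatenation. Two things are new here.

The first is a counting statement for polynomial shifts. It rests on Bergelson's PET induction \cite{Ber}, run with weights in the manner of Tao and Ziegler \cite{TZ1}. The second is a different recurrence mechanism. In \cite{OAI}, linear shifts are lifted to a nilpotent group of transformations, and recurrence holds with a positive probability independent of the models. We prove recurrence for polynomial shifts with probability close to $1$, and we let its range depend on the models. This needs only the qualitative equidistribution theorem of Leibman.

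\subsection{Construction of the densities}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:color}]
Call $E$ poor if \eqref{eq:rich} fails for some $\cP$. Any finitely many systems are contained in a single one, so by Theorem~\ref{thm:color} finitely many poor sets cannot cover $\N$. Hence some ultrafilter has no poor member. Let $d$ be its indicator function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Consider a finite coloring. Following \cite{Mor}, we choose large integers $y_1,y_2,\dots$ and sets $B_0\supseteq B_1\supseteq\cdots$ of positive upper density such that $a_iB_i$ is monochromatic, where $a_i=(y_1\cdots y_i)^s$. Let $B_0$ be a color class of positive upper density. By the polynomial Szemer\'edi theorem \cite{BL}, there is an arbitrarily large $y_i$ for which
\[
\{n\in B_{i-1}: n+P_j(y_{l+1}\cdots y_i)/a_l\in B_{i-1}\text{ for all }0\le l<i,\ j\le r\}
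\]
has positive upper density. Take for $B_i$ a subset of positive upper density on which the color of $a_in$ is constant. For some $l<i$ the sets $a_lB_l$ and $a_iB_i$ have the same color. Then $x=a_ln$ and $y=y_{l+1}\cdots y_i$, with $n\in B_i$ large, give a monochromatic configuration.

Finitely many exponents $s$ are handled together by passing to their product $s'$ and the polynomials $P_j(y^{s'/s})$. As in the previous proof, the compact set of ultrafilters all of whose members contain all these configurations is non-empty. It is invariant under multiplication by each $a\in\N$, because we may replace $P_j$ by $P_j/a$. It therefore supports a probability measure invariant under all these commuting maps. Let $d'(E)$ be the measure of the set of ultrafilters containing $E$.
\end{proof}

\begin{remark}
Unlike our densities, the density of \cite{RT} is given by a formula: it averages shift-invariant means of the sets $E/a=\{n:an\in E\}$. No density of that kind can work in Theorem~\ref{thm:main} or~\ref{thm:powers}. Indeed, for irrational $\alpha$ let
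\[
E=\{n:\|n^2\alpha\|_{\mathbb R/\Z}<\tfrac1{100},\ \|4n\alpha-\tfrac12\|_{\mathbb R/\Z}<\tfrac1{100}\}.
\]
By Weyl's theorem, every shift-invariant mean gives every $E/a$ the value $1/2500$. But $E$ contains no $\{x,x+y,x+2y,xy\}$, since $4xy=4(x+y)^2-3x^2-(x+2y)^2$.
\end{remark}

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} introduces the divisor weights and constructs bounded models for weighted functions. Section~\ref{sec:reform} formulates a counting statement and a dynamical statement, and derives Theorem~\ref{thm:color} from them. They are proved in Sections~\ref{sec:count} and~\ref{sec:dyn}.

\subsection*{Notation}

We write $[N]=\{1,\dots,N\}$, and $x_S=\prod_{j\in S}x_j$ for a list of numbers $(x_j)$. The symbol $\E$ denotes an expectation or an average. The letters $\ell$ and $p$ denote primes, and $v_\ell$ is the $\ell$-adic valuation. Functions on $\N$ are real-valued and are extended by zero to $\Z$. We put $\Delta_t(n)=t\,1_{t\mid n}$.

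\section{Preliminaries}\label{sec:prelim}

\subsection{Means and divisor weights}

Fix $K\in\N$. Our objects depend on a parameter $\theta=(w,N_1,\dots,N_K)\in\N^{K+1}$, and we put
\[
\Lim=\lim_{w\to\cU}\lim_{N_1\to\cU}\cdots\lim_{N_K\to\cU}.
\]
This is the limit along an ultrafilter on $\N^{K+1}$. A property holds for \emph{most} $\theta$ if it holds on a member of that ultrafilter. All conditions on $\theta$-dependent objects are imposed only for most $\theta$. We write $A\approx B$ if $\Lim|A-B|=0$. Constants are independent of $\theta$ unless we indicate otherwise.

Let $W=\prod_{\ell\le w}\ell$, and let $\beta$ be $\lambda$ conditioned on the integers coprime to $W$. The mean $\beta$ is invariant under shifts by $W\Z$, and
\begin{equation}\label{eq:dilate}
\beta_nf(tn)=\beta(\Delta_tf)\qquad\text{if }(t,W)=1.
\end{equation}
The same identity holds for $\lambda$ and all $t$.

Let $\omega_1,\dots,\omega_K$ be independent random integers coprime to $W$, with $\PP(\omega_i=n)$ proportional to $n^{-\sigma_{N_i}}$. As $N_i\to\cU$, the expectation over $\omega_i$ becomes $\beta$. For $\emptyset\ne T\subseteq[K]$ choose $D$, depending on $w$ and $(N_i)_{i\in T}$, with $\PP(\omega_T>D)\le1/w$. Define
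\[
t_T=\gcd(\omega_T,D!),\qquad \mu_T=\E\,\Delta_{t_T}.
\]
Then $t_T=\omega_T$ with probability at least $1-1/w$. The weight $\mu_T(n)$ is periodic, with period coprime to $W$, and depends only on the valuations $v_\ell(n)$ with $w<\ell\le D$. The valuations of $t_T$ are independent, and $\PP(\ell^a\mid t_T)\le(a+1)^K\ell^{-a}$.

\begin{lemma}\label{lem:forms}
Let $t_1,\dots,t_M$ be independent, each distributed as some $t_T$. Let $L=(L_1,\dots,L_M)$ be a random element of $\prod_{\ell>w}\Z_\ell^M$ whose components at different primes are independent. Suppose that each $L_i$ is Haar distributed, and that $\PP(\ell\mid L_i,\ \ell\mid L_j)\le\e_\ell$ for $i\ne j$. Then
\[
\E_t\Big|\E_L\prod_i\Delta_{t_i}(L_i)-1\Big|\le\exp\Big(C_{K,M}\sum_{\ell>w}(\e_\ell+\ell^{-2})\Big)-1.
\]
\end{lemma}

\begin{proof}
The inner expectation is a product of independent local factors $Z_\ell$, so the left side is at most $\prod_\ell(1+\E|Z_\ell-1|)-1$. We have $Z_\ell=1$ unless $\ell$ divides two of the $t_i$, an event of probability $O(\ell^{-2})$. The integral of $Z_\ell$ over this event is at most
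\[
\sum_{i\ne j}\E_L\,1_{\ell\mid L_i,\,\ell\mid L_j}\prod_{r}(v_\ell(L_r)+1)^{K+1}.
\]
The part where all $v_\ell(L_r)\le1$ is $O(\e_\ell)$. The rest is $O\big(\sum_{a\ge2}(a+1)^{M(K+1)}\ell^{-a}\big)=O(\ell^{-2})$.
\end{proof}

\subsection{Uniformity seminorms and nilmanifolds}

For bounded $f$ and non-zero $c_1,\dots,c_k\in W\Z$, define
\[
\|f\|_{(c_1,\dots,c_k)}^{2^k}=\lim_{U\to\infty}\E_{u^{(0)},u^{(1)}\in[U]^k}\,\beta_n\prod_{\epsilon\in\{0,1\}^k}f\Big(n+\sum_rc_ru_r^{(\epsilon_r)}\Big),
\]
and write $\|f\|_{k,c}$ when all $c_r$ equal $c$. These are the usual seminorms of the system given by $\beta$ and the shift by $W$; see \cite{HK,Host,TZ2}. They do not decrease when $k$ is increased or when $c_r$ is replaced by a non-zero multiple. Cubic averages converge along all F\o lner sequences, so
\begin{equation}\label{eq:local}
\|f\|_{k,c}^{2^k}=\lim_{Z\to\infty}\beta_n\|z\mapsto f(n+cz)\|_{U^k[Z]}^{2^k},
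\end{equation}
where $U^k[Z]$ is the Gowers norm.

A \emph{nilmanifold} is a quotient $X=G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. A \emph{polynomial orbit} is a map $\Z^d\to X$ of the form $v\mapsto\gamma_1^{p_1(v)}\cdots\gamma_r^{p_r(v)}x$, with $\gamma_i\in G$ and integer-valued polynomials $p_i$. We use the following known results.

\begin{theorem}[Inverse theorem and its converse]\label{thm:inverse}
Let $k\ge2$ and $\delta>0$.
\begin{enumerate}[label=(\roman*)]
\item {\rm(\cite{GTZ}, in the relative form of \cite[Section~5]{DK}.)} There are $\eta,M>0$ and a finite list of nilmanifolds with the following property. Let $Z'\in[10Z,20Z]$ be prime, and let $\nu\ge0$ satisfy $\|\nu-1\|_{U^{2k}(\Z/Z'\Z)}\le\eta$. If $|f|\le\nu$ on $[Z]$ and $\|f\|_{U^k[Z]}\ge\delta$, then $\E_{z\in[Z]}f(z)F(\gamma^zx)\ge\eta$ for some orbit on a listed nilmanifold and some $M$-Lipschitz $F$ with $|F|\le1$.
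\item {\rm(\cite[Corollary~11.6]{GT}.)} Let $F$ be continuous on a $(k-1)$-step nilmanifold. There is $\eta>0$ such that $\E_{z\in[Z]}|f(z)|\le1$ and $\|f\|_{U^k[Z]}\le\eta$ imply $|\E_{z\in[Z]}f(z)F(\gamma^zx)|\le\delta$ for all $\gamma,x$.
\end{enumerate}
\end{theorem}

We apply (i) to periodic $\nu$, with $Z$ large compared with the period. It then suffices that the $U^{2k}$ norm of $\nu-1$ over one period be small, as one sees by cutting $[Z']$ into three nearly equal intervals.

\begin{theorem}[Concatenation]\label{thm:concat}
For all $k$ and $\delta>0$ there are $J$ and $\eta>0$ with the following property. If $|f|\le1$ and $\|f\|_{k,c_i}\ge\delta$ for all $i\in[J]$, then $\|f\|_{2k-1,\gcd(c_i,c_j)}\ge\eta$ for some $i\ne j$.
\end{theorem}

This is the qualitative Bessel inequality for uniformity norms of Tao and Ziegler \cite[Section~1.5]{TZ2}, applied to the progressions $c_i\{-U,\dots,U\}$ with $U\to\infty$.

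\begin{theorem}[Leibman \cite{Lei}]\label{thm:leibman}
For every polynomial orbit $\xi\colon\Z^d\to G/\Gamma$ there are $q\in\N$ and a closed connected subgroup $H\le G$ with the following property. On each coset of $q\Z^d$, the map $\xi$ takes values in a closed $H$-orbit $Y$ and is well distributed there with respect to the Haar measure $m_Y$.
\end{theorem}

Finally, for fixed $X$ and $k$, the orbits $v\mapsto\gamma^{p(v)}x$ with $\deg p\le k$ lie in a set of polynomial orbits that is compact under pointwise convergence. Indeed, they are adapted to the filtration whose $i$th group is the $\lceil i/k\rceil$th term of the lower central series, and the Taylor coefficients of such a sequence can be reduced modulo $\Gamma$ into a compact set \cite[Appendices~B and~C]{GTZ}.

\subsection{Local nilsequences and models}

Fix $T$, and write $t=t_T$ and $\mu=\mu_T$. The functions and integers in this subsection may depend on $w$ and $(N_i)_{i\in T}$, but not on the other $N_i$.

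Put $\mathfrak s(c)=\sum_{\ell\mid c,\,\ell>w}1/\ell$. A \emph{modulus} is a positive multiple $c$ of $W$ with $\mathfrak s(c)\approx0$. It is \emph{smooth} if it depends only on $w$ and has no prime factor above $w$. For every modulus $c$ and every $k$,
\begin{equation}\label{eq:uniform}
\sup_{|\kappa|\le1}\big\|\E_t\,\kappa(t)(\Delta_t-1)\big\|_{k,c}\approx0.
\end{equation}
To see this, expand the seminorm and apply Lemma~\ref{lem:forms}, with $\e_\ell=\ell^{-1}$ for $\ell\mid c$ and $\e_\ell=\ell^{-2}$ otherwise. In particular, if $u_k(n)$ is the $U^k$ norm of $z\mapsto\mu(n+cz)-1$ over a period, then $\beta(u_k^{2^k})\approx0$.

\begin{definition}
For a modulus $c$, let $\cN_c$ be the set of functions $\psi=F\circ\xi$ of the following form. The function $F$ is continuous on a nilmanifold $X=G/\Gamma$, and $F$ and $X$ are independent of $\theta$. The map $\xi\colon\N\to X$ is locally an orbit: for each $Z$, and all $n$ outside a $\beta$-null set, there is $\gamma\in G$ with $\xi(n+cz)=\gamma^z\xi(n)$ for $|z|\le Z$.
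\end{definition}

Continuous functions of finitely many members of $\cN_c$ belong to $\cN_c$, and $\cN_c\subseteq\cN_{c'}$ if $c\mid c'$. For smooth $c$ and $h\in W\Z$ put
\[
\bias_c(\psi,h,t)=\lim_{Z\to\infty}\beta_n\big|\E_{z\in[Z]}\psi(tn+h+ctz)-\E_{z\in[tZ]}\psi(tn+h+cz)\big|.
\]
The limit exists by the mean ergodic theorem. Dropping the inner absolute value and using \eqref{eq:dilate} gives
\begin{equation}\label{eq:bias}
|\beta_n\psi(tn+h)-\beta(\psi)|\le\bias_c(\psi,h,t).
\end{equation}

\begin{lemma}\label{lem:bias}
If $\psi\in\cN_c$, then $\beta(\mu\psi)\approx\beta(\psi)$. If moreover $c$ is smooth, then $\sup_{h\in W\Z}\E_t\bias_c(\psi,h,t)\approx0$.
\end{lemma}

\begin{proof}
Let $k\ge2$ exceed the step of $X$. Write $\beta((\mu-1)\psi)=\beta_n\E_{z\in[Z]}((\mu-1)\psi)(n+cz)$ with $Z$ large. The inner average is $O(2+u_k(n))$. By Theorem~\ref{thm:inverse}(ii), it is small for almost all $n$ with $u_k(n)$ small. This proves the first claim.

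For the second, let $\Phi_{t,Z}(n)=\E_{z\in[Z]}(\Delta_t-1)(n+cz)\,\psi(n+h+cz)$. The bias equals $\lim_Z\beta(\Delta_t|\Phi_{t,Z}|)$. As $Z\to\infty$, the function $\Phi_{t,Z}$ becomes invariant under the shift by $c$, and $(c,t)=1$. So the bias also equals $\lim_Z\beta|\Phi_{t,Z}|$. For fixed $n$, the quantity $\E_t|\Phi_{t,Z}(n)|$ is the correlation of $\psi(n+h+cz)$ with $\E_t\kappa(t)(\Delta_t-1)(n+cz)$, for suitable signs $\kappa(t)$. The latter function of $z$ is periodic, with mean absolute value at most $2$. As $c$ is coprime to its period, its $U^k$ norm is the one in \eqref{eq:uniform}. Apply Theorem~\ref{thm:inverse}(ii) again.
\end{proof}

\begin{lemma}\label{lem:model}
Let $0\le f\le1$, let $\mathcal M$ be a non-empty multiplicatively closed set of moduli, and put $\cN=\bigcup_{c\in\mathcal M}\cN_c$. There are $g$ and $\psi_1,\psi_2,\ldots\in\cN$, all with values in $[0,1]$, such that $\Lim\beta|g-\psi_M|\le2^{-M}$ and
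\begin{equation}\label{eq:model}
\beta((f\mu-g)\psi)\approx0\quad(\psi\in\cN),\qquad\|f\mu-g\|_{k,c}\approx0\quad(k\in\N,\ c\in\mathcal M).
\end{equation}
If $\mathcal M$ is the set of all smooth moduli, we can also arrange that all $\psi_M$ lie in $\cN_c$ for a single smooth $c$, and that for every $M$
\begin{equation}\label{eq:approx}
\sup_{h\in W\Z}\PP_t\big(\beta_n|g-\psi_M|(tn+h)>2^{-M}\big)\approx0.
\end{equation}
\end{lemma}

The function $g$ need not belong to $\cN$. In the smooth case we call $g$ a \emph{$T$-model of $f$ with modulus $c$}.

\begin{proof}
By Lemma~\ref{lem:bias}, the positive functional $\psi\mapsto\Lim\beta(f\mu\psi)$ on $\cN$ is dominated by $\psi\mapsto\Lim\beta(\psi)$. View both as measures on the spectrum of the uniform closure of $\cN$. The Radon--Nikodym derivative takes values in $[0,1]$. Approximate it in $L^1$, to within $2^{-M-2}$, by a $[0,1]$-valued $\psi_M\in\cN$.

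Fix $M'$. For most $\theta$ we have $\beta|\psi_M-\psi_{M'}|\le2^{-M}$ for all $M<M'$. In the smooth case, Lemma~\ref{lem:bias} and \eqref{eq:bias} show that for most $\theta$ also
\[
\sup_h\PP_t\big(\beta_n|\psi_M-\psi_{M'}|(tn+h)>2^{-M}\big)\le1/M'\qquad(M<M').
\]
Let $M'(\theta)$ be the largest $M'\le w$ for which these inequalities hold, and put $g=\psi_{M'(\theta)}$. Since $\Lim M'(\theta)=\infty$, we obtain the approximation statements and the first part of \eqref{eq:model}. In the smooth case, if $\psi_M\in\cN_{c_M}$, we take $c=\prod_{M\le w}c_M$.

It remains to bound the seminorms of $\phi=f\mu-g$. Suppose $\|\phi\|_{k,c}\not\approx0$ for some $k\ge2$ and $c\in\mathcal M$. For large $Z$, the Gowers norm of $\phi$ in \eqref{eq:local} is at most $3+u_{2k}(n)$. Hence there is a constant $\delta>0$ such that, for most $\theta$ and all large $Z$, this norm exceeds $\delta$ on a set of $n$ of $\beta$-measure at least $\delta$. After discarding a set of measure $\approx0$, we can apply Theorem~\ref{thm:inverse}(i) to $\phi/2$, with majorant $(1+\mu)/2$, on each progression $n+c[Z]$ with $n$ in this set.

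Replace the resulting Lipschitz functions by members of a finite net. Let $X$ be the product of the listed nilmanifolds and a circle. Choose a continuous $F$ on $X$ for which suitable values of the circle coordinate select any member of the net, or the zero function. We have then attached to every $n$ an orbit in $X$ such that
\[
\kappa(n)=\E_{z\in[Z]}\phi(n+cz)F(\gamma_n^zx_n)\quad\text{satisfies}\quad\beta(\kappa)>\delta',
\]
where $\delta'>0$ is constant. For each residue $r$ modulo $Z$, the progressions $n+c[Z]$ with $\lfloor n/c\rfloor\equiv r$ tile the integers, and their orbits define a map $\xi$. The average over $r$ of $\beta(\phi\cdot F\circ\xi)$ is $\beta(\kappa)$. So one of these maps, say $\xi_Z$, has correlation greater than $\delta'$.

The $N$th measure in \eqref{eq:lambda} is asymptotically carried by the interval $\{n:N!/\sqrt N\le\log n<N!\sqrt N\}$, and these intervals are disjoint. On the $N$th interval put $\xi=\xi_{Z(N)}$, where $Z(N)$ is the largest $Z\le N$ for which the correlation exceeds $\delta'$ under the $N$th measure conditioned on $(n,W)=1$. Define $\xi$ arbitrarily elsewhere. Then $Z(N)\to\infty$ along $\cU$. Thus $F\circ\xi\in\cN_c$ and $\Lim\beta(\phi\cdot F\circ\xi)\ge\delta'$, which contradicts the first part of \eqref{eq:model}.
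\end{proof}

A \emph{block} is a set $I=T\cup\{i\}\subseteq[K]$ with $T\ne\emptyset$ and $\max T<i$. We call $T$ its \emph{tail} and $i$ its \emph{pivot}.

\begin{lemma}\label{lem:positive}
Let $I$ be a block with tail $T$, and let $g$ be a $T$-model of $f$. Then $\Lim\E\,f(\omega_I)1_{g(\omega_I)\le\eta}\le2\eta$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Let $\chi$ be Lipschitz with $1_{[0,\eta]}\le\chi\le1_{[0,2\eta]}$ on $[0,1]$. By \eqref{eq:dilate}, the left side is at most $\Lim\beta(\mu f\chi(g))$. By \eqref{eq:approx} and \eqref{eq:model}, this equals
\[
\lim_M\Lim\beta(\mu f\chi(\psi_M))=\lim_M\Lim\beta(g\chi(\psi_M))=\Lim\beta(g\chi(g))\le2\eta.\qedhere
\]
\end{proof}

\section{Analytic reformulation of the main result}\label{sec:reform}

Fix a polynomial system $\cP$. As in \cite{OAI}, a \emph{chain} is a list of blocks $I_j=T_j\cup\{i_j\}$, $j\in[m]$, with
\[
T_1<T_2<\dots<T_m<i_1<\dots<i_m.
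\]
The first statement says that weighted functions can be replaced by their models when counting configurations.

\begin{proposition}[Counting statement]\label{prop:count}
Fix a chain, and smooth moduli $A_1,\dots,A_m$ with $w!A_{j+1}\mid A_j$. Let $F_S$, for $\emptyset\ne S\subseteq[m]$, and $f_2,\dots,f_m$ be $[0,1]$-valued functions that depend on $\theta$ only through $w$. Let $g_j$ be a $T_j$-model of $f_j$. Define
\begin{multline*}
\Lambda(\phi_2,\dots,\phi_m)=\beta_{n_1}\cdots\beta_{n_m}\prod_{j=1}^m\mu_{T_j}(n_j)\prod_SF_S(n_S)\\
\times\prod_{j=2}^m\prod_{P\in\cP_j}\phi_j\Big(n_j+\frac{P(A_1n_1,\dots,A_{j-1}n_{j-1})}{A_j}\Big).
\end{multline*}
Then $\Lambda(f_2\mu_{T_2},\dots,f_m\mu_{T_m})\approx\Lambda(g_2,\dots,g_m)$.
\end{proposition}

The second says that finitely many models recur simultaneously.

\begin{proposition}[Dynamical statement]\label{prop:dyn}
For $\rho\in[R]$, let $I_\rho=T_\rho\cup\{i_\rho\}$ be a block and let $g_\rho$ be a $T_\rho$-model with modulus $c$. Let $Q_\rho$ be a polynomial of degree at most $k$ whose coefficients are functions of $w$ and of the $\omega_l$ with $l<i_\rho$, $l\notin T_\rho$. Assume that its constant term lies in $W\Z$ and its other coefficients lie in $w!c\Z$. Then for all $\e,\eta>0$ there is $B\in\N$ such that
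\[
\Lim\PP\Big(\exists b\in[B]\ \forall\rho:\ \big|g_\rho(\omega_{I_\rho}+Q_\rho(b))-g_\rho(\omega_{I_\rho}+Q_\rho(0))\big|<\eta\Big)\ge1-\e.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:color} assuming Propositions~\ref{prop:count} and~\ref{prop:dyn}]
Suppose $r$ colors are used. Choose $K$ so that every $r$-coloring of the subsets of $[K]$ has a chain all of whose non-empty unions have one color. Such a $K$ exists, as in \cite{Alw,OAI}. Indeed, Ramsey's theorem gives a large set on which the color of a subset depends only on its size. Folkman's theorem then gives $m$ even sizes with monochromatic subset sums, and we take a chain with these sizes inside the large set.

For $i=K,K-1,\dots,1$ we construct a smooth modulus $V_i$, constants $B_i\in\N$ and $\eta_i>0$, and a random variable $b_i\in[B_i]$. For any values of the $b_l$ we write
\[
A(I)=\prod_{l\in I}b_lV_l.
\]
At stage $i$ we also choose a model $g_{I,A,E}$ of $n\mapsto1_E(An)$, relative to the tail of $I$. We do so for every block $I$ with $\min I=i$, each of the finitely many possible values $A$ of $A(I)$, and every color class $E$.

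Suppose the stages $l>i$ are complete. Let $c$ be a common smooth modulus of the models chosen so far, and put
\[
V_i=(w!)^2c\prod_{l>i}B_l!\,V_l.
\]
Consider any chain, indices $a<j$ with $\min I_a=i$, a polynomial $P\in\cP_j$, a color class $E$, and fixed values of $(b_l)_{l>i}$. Put $x_l=A(I_l)\omega_{I_l}$ for $l\ge a$, and regard
\[
Q(b_i)=P(0,\dots,0,x_a,\dots,x_{j-1})/A(I_j)
\]
as a polynomial in $b_i$. Only $x_a$ depends on $b_i$, so $Q(0)$ is obtained by setting $x_a=0$. By the choice of the $V_l$, the block $I_j$, the model $g=g_{I_j,A(I_j),E}$ and the polynomial $Q$ satisfy the hypotheses of Proposition~\ref{prop:dyn}. Apply it to all these triples at once. We obtain $B_i$ and a random $b_i\in[B_i]$ such that, outside an event of limiting probability at most $1/(4K)$, all the triples satisfy
\begin{equation}\label{eq:step}
\big|g(\omega_{I_j}+Q(b_i))-g(\omega_{I_j}+Q(0))\big|<\min_{l>i}\eta_l.
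\end{equation}
If there are no triples, take $B_i=1$. Now choose the models of stage $i$. By Lemma~\ref{lem:positive}, we can choose $\eta_i$ so small that, outside an event of limiting probability at most $1/(4K)$, all of them satisfy
\begin{equation}\label{eq:center}
A\omega_I\in E\ \Longrightarrow\ g_{I,A,E}(\omega_I)>m\eta_i.
\end{equation}
This completes stage $i$.

With limiting probability at least $1/2$, none of the exceptional events occurs. For such an outcome, give $I\subseteq[K]$ the color of $A(I)\omega_I$. We find a chain and a color class $E$ that contains all products $x_S$ of the numbers $x_j=A(I_j)\omega_{I_j}$. Put $A_j=A(I_j)$ and $g_j=g_{I_j,A_j,E}$. Starting from \eqref{eq:center} and applying \eqref{eq:step} for $a=j-1,\dots,1$, we get
\[
g_j\big(\omega_{I_j}+P(x_1,\dots,x_{j-1})/A_j\big)>\min_l\eta_l\qquad(P\in\cP_j).
\]

There are finitely many choices for the chain, for $E$ and for the values of the $b_l$. So for one fixed choice,
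\[
\Lim\E\prod_S1_E(x_S)\prod_j\prod_{P\in\cP_j}g_j\big(\omega_{I_j}+P(x_1,\dots,x_{j-1})/A_j\big)>0.
\]
The blocks are disjoint, and the limits at the pivots are taken before those at the tails. By \eqref{eq:dilate}, the left side is therefore $\Lim\Lambda(g_2,\dots,g_m)$, with $F_S(n)=1_E(A_Sn)$. By Proposition~\ref{prop:count}, the count with the functions $1_E(A_j\,\cdot)\mu_{T_j}$ is positive for some $\theta$. For this $\theta$ the weights are bounded. Hence the set of $n$ with $\mathcal C_\cP(A_1n_1,\dots,A_mn_m)\subseteq E$ has positive measure for $\beta_{n_1}\cdots\beta_{n_m}$. Finally, $\lambda(f)\ge(AW)^{-1}\beta_nf(An)$ for $f\ge0$ and $A\in\N$, and \eqref{eq:rich} follows.
\end{proof}

\section{Proof of the counting statement}\label{sec:count}

We replace the factors of $\Lambda$ one at a time. It suffices to treat a count $\Lambda_0$ in which the function at one position $(j,P)$ is
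\[
\phi=f_j\mu_{T_j}-g_j,
\]
and the function at every other position $(a,P')$ is $f_a\mu_{T_a}$ or $g_a$. We assume $\Lambda_0\not\approx0$ and seek a contradiction.

\subsection{Forms and parameters}

Write $x_a=A_an_a$ and $\nu=(1+\sum_a\mu_{T_a})/(m+1)$. We will introduce finitely many random parameters of two kinds. A \emph{prime parameter} is a prime $p\in(\exp\sqrt{\log Y},Y]$, chosen with probability proportional to $1/p$. A \emph{shift parameter} has the form $h=w!A_1\Pi^eu$. Here $\Pi$ is the product of the prime parameters, $e$ is a sufficiently large constant, and $u$ is uniform in $[Y]$. For certain shift parameters, called \emph{cube parameters}, $u$ is instead uniform in $[U]$. All the $p$ and $u$ are independent.

Let $\Av$ be the following average, for fixed $\theta$. First apply $\beta_{n_1}\cdots\beta_{n_m}$, then take the expectation over the parameters, then let $U\to\cU$, and finally let $Y\to\cU$.

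A \emph{form of level $a$} is an expression $L=x_a+R$, where $R$ is a polynomial over $\Q$ in $x_1,\dots,x_{a-1}$, the parameters, and the inverses of the prime parameters. As formal expressions, our forms will not depend on $\theta$. We write $\nu[L]=\nu(L/A_a)$, which makes sense because the denominators are invertible modulo the period of $\nu$. For every finite set $\mathcal L$ of distinct forms,
\begin{equation}\label{eq:forms}
\Av\prod_{L\in\mathcal L}\nu[L]\approx1.
\end{equation}
Indeed, by periodicity we may take the $n_a$ and the $u$ to be Haar distributed in $\prod_{\ell>w}\Z_\ell$, and the $p$ to be Haar distributed in its units. Each form is then Haar distributed, and two forms of different levels are independent. The difference of two forms of the same level is a fixed non-zero Laurent polynomial. For large $w$ it is non-zero modulo every $\ell>w$, so it vanishes modulo $\ell$ with probability $O(1/\ell)$. Lemma~\ref{lem:forms} applies with $\e_\ell=O(\ell^{-2})$.

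A \emph{weighted count} is an expression
\[
\Av\prod_{S\in\mathcal S}F_S\prod_{L\in\mathcal L}\varphi_L.
\]
Here $F_S=O(1)$ is a function of $n_S$ and the parameters, and $\varphi_L=O(\nu[L])$ is a function of $L$ and the parameters. Thus $\Lambda_0$ is a weighted count with forms $x_a$ and $x_a+P'$. We absorb $F_{\{a\}}$ into $\varphi_{x_a}$, so that all $S\in\mathcal S$ have at least two elements. We will pass through finitely many weighted counts, with the square of each bounded by a constant times the next. None of them can then be $\approx0$.

\subsection{Removing the products}

For a prime parameter $p$ we have the Tur\'an--Kubilius estimate $\beta|\E_p\Delta_p-1|^2\le(\sum_p1/p)^{-1}$, and the right side tends to $0$ as $Y\to\infty$. By \eqref{eq:dilate}, multiplying a variable $n_a$ by a new prime parameter does not change $\Av$.

Fix $a\ne j$, and take new prime parameters $p_1,\dots,p_J$. For $r\in[J]$, substitute
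\[
(n_j,n_a)\mapsto\Big(p_rn_j,\ n_a\prod_{r'\ne r}p_{r'}\Big).
\]
Call a form homogeneous if it is so when $x_j$ has degree $1$, $x_a$ has degree $-1$, and everything else has degree $0$. After the substitution, the factors $F_S$ with $j,a\in S$ do not depend on $r$. Neither does $\nu[L]$ for homogeneous $L$, since $\nu$ is invariant under multiplication by large primes.

Average over $r$ and apply Cauchy--Schwarz, using the product of these $\nu[L]$ as weight. Its mass is $\approx1$ by \eqref{eq:forms}. The factors $F_S$ with $j,a\in S$ disappear. The diagonal terms contribute $O_\theta(1/J)$. In each other term, $J-2$ of the primes merely multiply $n_a$, and we remove them again. Letting $J\to\infty$, we obtain a weighted count with two new prime parameters $p,q$.

In this count, a form $L$ has been replaced by the forms proportional to $L(px_j,qx_a)$ and $L(qx_j,px_a)$. These coincide exactly when $L$ is homogeneous, and in that case the weight occurs only once. Forms that come from different $L$ are different, as one sees by setting $p=q=1$.

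We do this for each $a\ne j$, and call the two new primes $p_a,q_a$. Afterwards no $S\in\mathcal S$ contains $j$. The form $x_j+P$ and its descendants are never homogeneous, because $x_j$ has degree $1$ and the monomials of $P$ have degree at most $0$. So one of the resulting forms, the \emph{target} $L_*$, carries exactly the factor $\phi(z)$, where
\begin{equation}\label{eq:z}
z=\pi n_j+P(q_1x_1,\dots,q_{j-1}x_{j-1})/A_j,\qquad\pi=\prod_{a\ne j}p_a.
\end{equation}

\subsection{Reduction to a cube}

A \emph{move} is a substitution $\tau_h$, depending on a tuple $h$ of new shift parameters, that adds to each $x_a$ a polynomial in the lower variables and the parameters which vanishes at $h=0$. Inverses of prime parameters are allowed. For large $e$ and $w$ the increment of each $n_a$ lies in $W\Z$, so a move preserves $\beta_{n_1}\cdots\beta_{n_m}$.

To \emph{apply} a move, we substitute it, average over $h$, and use Cauchy--Schwarz with weight $\prod\nu[L]$, the product being over the forms fixed by the move. A fixed form then carries the factor $\nu[L]$. We call it, and all its descendants, \emph{spent}; the other forms are \emph{active}. A form that is not fixed is replaced by $L\circ\tau_h$ and $L\circ\tau_{h'}$, each with a copy of its factor. Setting $h=h'=0$ shows that the forms remain distinct.

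Fix a level $a$ and a tuple $y$ of variables of lower index. The \emph{distance} between two forms of level $a$ is the degree in $y$ of their difference, taken to be $0$ if the difference does not involve $y$. It satisfies the ultrametric inequality. The move \emph{centered at} $L_0=x_a+R_0$ is
\[
y\mapsto y+h,\qquad x_a\mapsto x_a+R_0(y)-R_0(y+h).
\]
It sends a form $L$ of level $a$ to $L_0+(L-L_0)(y+h)$. So it fixes the forms at distance $0$ from $L_0$. A form at distance $d\ge1$ from $L_0$ is displaced by at most $d-1$.

It follows that \emph{any ball can be cleared of active forms by finitely many moves centered in it}. For radius $0$, one move suffices. In a ball of radius $d\ge1$, the active forms occupy finitely many balls of radius $d-1$. Moves centered in the large ball keep the descendants of each such form in its own small ball. By induction we can clear the small balls one after another.

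We now proceed in three steps.
\begin{enumerate}[label=(\arabic*)]
\item Apply $x_j\mapsto x_j+h$. The remaining $F_S$ are fixed and disappear, and all forms of level below $j$ become spent. Then, for each $a>j$, clear level $a$ using $y=x_j$.
\item From now on use level $j$ and $y=(x_1,\dots,x_{j-1})$. Let $d$ be the largest distance from the target to an active form. If $d\ge2$, clear the occupied balls of radius $d-1$ that do not contain the target, and at each move let $L_*\circ\tau_h$ be the new target. This lowers $d$. Repeat until $d\le1$.
\item While there is an active $L_0$ at distance $1$ from the target, choose a variable with non-zero coefficient $\kappa$ in $L_*-L_0$. Apply the move centered at $L_0$ that shifts only this variable. It clears the ball of radius $0$ around $L_0$ and keeps every other active form in its ball of radius $0$, so this process stops.
\end{enumerate}
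The parameters introduced in (1) and (3) are the cube parameters.

Let us follow the set $\mathcal L_*$ of forms of level $j$ that differ from the target by a term not involving $x$. Before (1) all forms vanish at $x=0$, so $\mathcal L_*=\{L_*\}$. Descendants of other forms never enter $\mathcal L_*$, as one sees by setting the new parameters to $0$. A move in (1) replaces each $L\in\mathcal L_*$ by $L+h$ and $L+h'$. A move in (2) creates two copies of $\mathcal L_*$ at distance $d-1\ge1$ from each other, and we follow the first. A move in (3) replaces each $L\in\mathcal L_*$ by $L+\kappa h$ and $L+\kappa h'$. Cube parameters enter the active forms of level $j$ only through terms not involving $x$. So they occur neither in the moves of (2) nor in the coefficients $\kappa$.

At the end, $\mathcal L_*$ is a cube of forms carrying copies of $\phi$, and all other forms are spent. We can delete the spent forms one at a time. Given a spent $L$, there is a move that fixes $\mathcal L_*$ but not $L$. If $L$ has level $a>j$, use $x_a\mapsto x_a+h$; otherwise use the move centered at the target. Replace $\nu[L]$ by $\nu[L]-1$ and apply this move. The result is the average of $(\nu[L\circ\tau_h]-1)(\nu[L\circ\tau_{h'}]-1)$ times weights at other distinct forms, which is $\approx0$ by \eqref{eq:forms}.

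We conclude that, for some constant $k$,
\begin{equation}\label{eq:cube}
\Av\prod_{\epsilon\in\{0,1\}^k}\phi\Big(z'+\sum_{r=1}^kc_ru_r^{(\epsilon_r)}\Big)\not\approx0,\qquad c_r=\frac{\pi\kappa_r\,w!A_1\Pi^e}{A_j}.
\end{equation}
Here $z'$ is $z$ composed with the moves of (2). Each $\kappa_r$ is a fixed non-zero Laurent polynomial in the parameters other than the cube parameters.

\subsection{Concatenation}

In \eqref{eq:cube} we may replace $z'$ by $z$, because moves preserve the mean. The average over the cube parameters is a non-negative function $\Xi(z)$. With probability tending to $1$, the prime parameters are distinct. The second term of $z$ in \eqref{eq:z} is then a non-constant polynomial in $n_1,\dots,n_{j-1}$ modulo each prime factor of $\pi$. So it takes each value modulo $\pi$ with probability $O(1/\pi)$. By \eqref{eq:dilate}, the mean of $\Xi(z)$ is $O(\beta(\Xi))$.

Put $c=|c_1\cdots c_k|$. We need two facts about this random integer.

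First, up to sign, $c$ is a non-zero integer polynomial in the $p$ and the $u$, and this polynomial depends only on $w$. As $Y\to\infty$, its variables equidistribute in $\Z_\ell^\times$ and $\Z_\ell$, respectively, for each $\ell\le w$. Hence there is a smooth modulus $c_0$ such that, with limiting probability at least $1-1/w$, we have $c\ne0$ and $\prod_{\ell\le w}\ell^{v_\ell(c)}$ divides $c_0$. For the same reason $\PP(c=0)\to0$, and we ignore this event.

Second, let $w<\ell\le(\log Y)^2$. Each $p$ or $u$ lies in a given class modulo $\ell$ with probability $O(1/\ell)$, by the Brun--Titchmarsh inequality in the case of $p$. Thus $\PP(\ell\mid c)=O(1/\ell)$. Since $c$ has $O_w(\log Y)$ prime factors, $\lim_Y\E\,\mathfrak s(c)=O(1/w)$.

By \eqref{eq:cube} and the monotonicity of the seminorms, $\lim_Y\E\|\phi\|_{k,c}^{2^k}\not\approx0$. Also $\|\phi\|_{k,c}\le2+\|\mu_{T_j}-1\|_{k,c}$, and $\lim_Y\E\|\mu_{T_j}-1\|_{k,c}^{2^k}\approx0$ by Lemma~\ref{lem:forms} and the second fact. So there is a constant $\delta>0$ such that, for most $\theta$,
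\[
\lim_Y\PP(\|\phi\|_{k,c}>2\delta)>\delta.
\]

Let $J$ be given by Theorem~\ref{thm:concat}. For most $\theta$ we can successively choose values $c^{(1)},\dots,c^{(J)}$ of $c$ such that
\[
\|\phi\|_{k,c^{(r)}}>2\delta,\qquad\mathfrak s(c^{(r)})\le w^{-1/2},\qquad\gcd(c^{(r)},c^{(r')})\mid c_0\quad(r\ne r').
\]
Indeed, the limiting probability that $\mathfrak s(c)>w^{-1/2}$, or that $c$ shares a prime $\ell>w$ with an earlier choice, is $O(Jw^{-1/2})$. These choices depend only on $w$ and $(N_i)_{i\in T_j}$.

The product $c^*=\prod_rc^{(r)}$ is a modulus. Apply Lemma~\ref{lem:model} to $f_j$ and the powers of $c^*$. We get a $[0,1]$-valued $g^*$ with $\|f_j\mu_{T_j}-g^*\|_{2k-1,c^*}\approx0$. The function $g^*-g_j$ is bounded by $1$, and $\|g^*-g_j\|_{k,c^{(r)}}\ge\delta$ for all $r$ and most $\theta$. By Theorem~\ref{thm:concat}, $\|g^*-g_j\|_{2k-1,c'}\not\approx0$ for some $c'=\gcd(c^{(r)},c^{(r')})$ with $r\ne r'$. On the other hand, \eqref{eq:model} gives
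\[
\|g^*-g_j\|_{2k-1,c'}\le\|f_j\mu_{T_j}-g^*\|_{2k-1,c^*}+\|\phi\|_{2k-1,c_0}\approx0.
\]
This contradiction proves Proposition~\ref{prop:count}.\qed

\section{Proof of the dynamical statement}\label{sec:dyn}

Finitely many nilsequences always recur simultaneously. A model, however, is only an $L^1$ limit of local nilsequences, and the error of an approximation might concentrate on the rare times at which that approximation recurs. We first show that a stationarity condition rules this out.

\subsection{Balanced orbits}

In this section $\E_v$ and $\E_b$ denote Ces\`aro limits over $\N$. A polynomial orbit $\xi(v,b)$ on $\Z^2$ is \emph{balanced} if the limiting distribution of $v\mapsto\xi(v,b)$ is the same for all $b$. A tuple of balanced orbits need not be balanced.

\begin{lemma}\label{lem:balanced}
For $0\le\rho\le R$, let $\psi_\rho=F_\rho\circ\xi_\rho$, where $\xi_\rho$ is a polynomial orbit on $\Z^2$ and $F_\rho$ is continuous with values in $[0,1]$. For every $\delta>0$ there is $C$ with the following property. If $\psi'_\rho=F'_\rho\circ\xi'_\rho$ are of the same form, on arbitrary nilmanifolds, and each pair $(\xi_\rho,\xi'_\rho)$ is balanced, then
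\[
\E_v\prod_\rho\psi_\rho(v,0)\le\delta+\sum_\rho\E_v|\psi_\rho-\psi'_\rho|(v,0)+C\,\E_b\E_v\prod_\rho\psi'_\rho(v,b).
\]
\end{lemma}

The point is that $C$ does not multiply the error terms.

\begin{proof}
Apply Theorem~\ref{thm:leibman} to $\xi=(\xi_\rho)_\rho$ and to its restriction to $b=0$. We get connected groups $H$ and $H_0$, and a common $q$. Fix $v_0\in[q]$, and put $Y=H\xi(v_0,0)$ and $Y_0=H_0\xi(v_0,0)$. Since lattices are discrete, a connected Lie subgroup is determined by a tangent space of one of its orbits. In particular, $Y_0\subseteq Y$ gives $H_0\le H$.

Choose a compact neighborhood $O$ of the identity in $H$ whose elements change $\prod_\rho F_\rho$ by at most $\delta$. Let $\kappa$ be the average of the translates $h_*m_{Y_0}$ over $h\in O$, with respect to Haar measure. By compactness of $Y$, we have $\kappa\le C_0m_Y$ for some $C_0$, which we take to be the same for all $v_0$. Nothing so far depends on the $\xi'_\rho$.

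Now apply Theorem~\ref{thm:leibman} to $\tilde\xi=(\xi_\rho,\xi'_\rho)_\rho$ and to its restriction to $b=0$. We get groups $\tilde H_0\le\tilde H$ and a multiple $\tilde q$ of $q$. Let $\pi$ be the projection that forgets the primed coordinates, and let $\pi_\rho$ be the projection to the $\rho$th pair. Let $\tilde Y$ be the closure of $\tilde\xi$ on a coset of $\tilde q\Z^2$ contained in $(v_0,0)+q\Z^2$.

The connected set $Y$ is the union of the finitely many closed $\pi(\tilde H)$-orbits $\pi(\tilde Y)$. So $\pi(\tilde Y)=Y$ and $\pi(\tilde H)=H$. In the same way $\pi(\tilde H_0)=H_0$. Since the $\rho$th pair is balanced, its limiting distributions on $\Z^2$ and on $\Z\times\{0\}$ agree. Comparing the dimensions of their supports gives
\begin{equation}\label{eq:same}
\pi_\rho(\tilde H_0)=\pi_\rho(\tilde H).
\end{equation}

Write $m_{\tilde Y}=\int m_y\,dm_Y(y)$, where the $m_y$ are the Haar measures on the fibers of $\pi$. They are defined for all $y\in Y$ and satisfy $\tilde h_*m_y=m_{\pi(\tilde h)y}$ for $\tilde h\in\tilde H$. The measure $\tilde m_0=\int m_y\,dm_{Y_0}(y)$ is $\tilde H_0$-invariant. By \eqref{eq:same}, its image under $\pi_\rho$ is invariant under $\pi_\rho(\tilde H)$, which acts transitively on $\pi_\rho(\tilde Y)$. So this image is $(\pi_\rho)_*m_{\tilde Y}$.

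The measure $\tilde\kappa=\int m_y\,d\kappa(y)$ is an average of $\tilde H$-translates of $\tilde m_0$, so it has the same images under the $\pi_\rho$. It also satisfies $\tilde\kappa\le C_0m_{\tilde Y}$. Therefore
\begin{align*}
\int\prod_\rho F_\rho\,dm_{Y_0}&\le\delta+\int\prod_\rho F_\rho\,d\tilde\kappa\\
&\le\delta+\sum_\rho\int|F_\rho-F'_\rho|\,dm_{\tilde Y}+C_0\int\prod_\rho F'_\rho\,dm_{\tilde Y}.
\end{align*}
Average this over the cosets and over $v_0$. The integrals on the right become averages over $(v,b)\in\Z\times q\Z$. By balance, the error terms are those in the statement. The lemma follows with $C=qC_0$.
\end{proof}

\subsection{Recurrence at one pivot}

\begin{lemma}\label{lem:pivot}
In Proposition~\ref{prop:dyn}, suppose that all pivots equal $i$. There is $B$, depending on the models and on $k,\e,\eta$ but not on the $Q_\rho$, such that $(\omega_l)_{l<i}$ satisfies the following with limiting probability $1$:
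\[
\beta\Big\{n:\exists b\in[B]\ \forall\rho:\ \big|g_\rho(\omega_{T_\rho}n+Q_\rho(b))-g_\rho(\omega_{T_\rho}n+Q_\rho(0))\big|<\eta\Big\}\ge1-\e.
\]
\end{lemma}

\begin{proof}
Let $\psi_{\rho,M}=F_{\rho,M}\circ\xi_{\rho,M}\in\cN_c$ be the approximants of $g_\rho$. Passing to products, we may assume that $\xi_{\rho,M}$ is a coordinate of $\xi_{\rho,M+1}$. For each $\rho$, enumerate the \emph{test functions} $F\circ\xi_{\rho,M}$, where $M\in\N$ and $F$ runs through a countable dense set of continuous functions bounded by $1$.

Suppose the lemma is false. Then for every $B$ there are polynomials $Q_\rho$ for which the inequality fails with positive limiting probability. These polynomials are independent of $\omega_{T_\rho}$. By \eqref{eq:approx} and Lemma~\ref{lem:bias}, we can therefore fix $\theta$ with $w\ge B$, and values of $(\omega_l)_{l<i}$, such that the inequality fails and the following hold for all $\rho$, all $M,q\in[B]$ and all $|b|\le B$:
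\begin{itemize}
\item the number $t_\rho=\omega_{T_\rho}$ equals $t_{T_\rho}$, and $\xi_{\rho,M}$ is locally an orbit;
\item $\beta_n|g_\rho-\psi_{\rho,M}|(t_\rho n+Q_\rho(b))\le2^{-M}$;
\item $\bias_{qc}(\psi,Q_\rho(b),t_\rho)\le1/B$ for the first $B$ test functions $\psi$.
\end{itemize}

Evaluate $g_\rho$ and all the $\xi_{\rho,M}$ at the points
\[
t_\rho(n+czv)+Q_\rho(b),\qquad(v,b)\in\Z^2.
\]
This gives an array in a compact metrizable product space that does not depend on $B$. The mean $\lim_{Z\to\cU}\E_{z\in[Z]}\beta_n$ induces a Borel probability measure on this space. Let $\mathbf P$ be a weak limit point of these measures as $B\to\infty$. We write $\mathbf E$ for its expectation, and denote the coordinates by $g_\rho(v,b)$ and $\xi_{\rho,M}(v,b)$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\mathbf P$ is invariant under the shift in $v$;
\item $\mathbf E|g_\rho(v,b)-F_{\rho,M}(\xi_{\rho,M}(v,b))|\le2^{-M}$ for all $v,b$;
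\item the event $\mathcal F$ that $\max_\rho|g_\rho(0,b)-g_\rho(0,0)|\ge\eta$ for every $b\ge1$ has probability at least $\e$;
\item almost surely, every $\xi_{\rho,M}$ is a balanced polynomial orbit.
\end{enumerate}
Properties (a) and (b) are immediate, and (c) holds because the conditions defining $\mathcal F$ are closed.

We verify (d). Before the limit, on any finite window and for almost all $n$, the array $\xi_{\rho,M}$ has the form $\gamma^{t_\rho zv+(Q_\rho(b)-Q_\rho(0))/c}x$. The compactness statement after Theorem~\ref{thm:leibman} shows that it is $\mathbf P$-almost surely a polynomial orbit. Next fix $b$ and a test function $\psi=F\circ\xi_{\rho,M}$, and put
\[
y_v=F(\xi_{\rho,M}(v,b))-F(\xi_{\rho,M}(v,0)).
\]
Fix $q\ge1$ and let $B$ be large. Then $qc$ divides $Q_\rho(b)-Q_\rho(0)$. So long averages of $\psi$ with step $qc$, started at $t_\rho n+Q_\rho(b)$ and at $t_\rho n+Q_\rho(0)$, are asymptotically equal. By the bias bound, the corresponding averages with step $qct_\rho$ differ by at most $2/B$ in $L^1(\beta_n)$. Their difference is the average of $y_q$ over $z$, and $y_0$ does not depend on $z$. Hence the expectation of $y_0y_q$ is at most $4/B$ in absolute value. Under $\mathbf P$ the $y_v$ are therefore orthogonal, so $\E_vy_v=0$ almost surely. This proves (d).

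By (c), there are $1$-Lipschitz functions $\chi_\rho\colon[0,1]\to[0,1]$, each supported on an interval of length less than $\eta$, such that $\mathbf E\,1_{\mathcal F}\prod_\rho\chi_\rho(g_\rho(0,0))>0$. Let $\mathcal F_v$ be the event $\mathcal F$ shifted by $v$, and define
\[
f_\rho(v,b)=\chi_\rho(g_\rho(v,b))\quad(1\le\rho\le R),\qquad f_0(v,b)=1_{\mathcal F_v}\prod_{\rho=1}^Rf_\rho(v,0).
\]
Then
\begin{equation}\label{eq:contra}
\mathbf E\prod_{\rho=0}^Rf_\rho(0,0)>0,\qquad\prod_{\rho=0}^Rf_\rho(v,b)=0\quad\text{for all }v\text{ and all }b\ge1.
\end{equation}

Each $f_\rho$ has $[0,1]$-valued approximants $f_{\rho,M}$, which are continuous functions of polynomial orbits, with $\mathbf E|f_\rho-f_{\rho,M}|(v,b)\le2^{-M}$ for all $v,b$. Moreover, for fixed $\rho$, any two of these orbits form a balanced pair. For $\rho\ge1$ this follows from (b) and (d). For $\rho=0$, note that by (b) the variable $f_0(0,0)$ is measurable with respect to the $\xi_{\rho,M}$, up to a null set. Approximate it by continuous functions of finitely many of their coordinates, and shift in $v$. The resulting orbits do not depend on $b$, so they are balanced.

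By \eqref{eq:contra}, the expectation of $\E_b\E_v\prod_\rho f_{\rho,M'}(v,b)$ is at most $(R+1)2^{-M'}$. So this average tends to $0$ almost surely as $M'\to\infty$. Fix $M$, apply Lemma~\ref{lem:balanced} to each outcome, and let $M'\to\infty$ and then $\delta\to0$. Almost surely,
\[
\E_v\prod_\rho f_{\rho,M}(v,0)\le\liminf_{M'\to\infty}\sum_\rho\E_v|f_{\rho,M}-f_{\rho,M'}|(v,0).
\]
By (a) and Fatou's lemma, $\mathbf E\prod_\rho f_{\rho,M}(0,0)\le(R+1)2^{-M}$. Letting $M\to\infty$ contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Recurrence at all pivots}

\begin{proof}[Proof of Proposition~\ref{prop:dyn}]
We choose constants $B_K,\dots,B_1$ in this order. Given $B_l$ for $l>i$, list the model $g_\rho$ once for each pair $(\rho,b'')$ with $i_\rho=i$ and $1\le b''\le\prod_{l>i}B_l$. Let $B_i$ be the constant that Lemma~\ref{lem:pivot} gives for this list, with $\e/K$ in place of $\e$.

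We then choose random $b_1,\dots,b_K$ in the opposite order, with $b_i\in[B_i]$ a function of $\omega_1,\dots,\omega_i$ and of $w,N_1,\dots,N_{i-1}$. The product $b'=b_1\cdots b_{i-1}$ takes boundedly many values and does not depend on $\omega_i$. For each of its values, apply Lemma~\ref{lem:pivot} to the polynomials $b\mapsto Q_\rho(b'bb'')$. This is allowed because $B_i$ does not depend on the polynomials. Outside an event of limiting probability at most $\e/K$, we find $b_i\in[B_i]$ such that
\[
\big|g_\rho(\omega_{I_\rho}+Q_\rho(b'b_ib''))-g_\rho(\omega_{I_\rho}+Q_\rho(0))\big|<\eta
\]
for all listed pairs $(\rho,b'')$. On the exceptional event put $b_i=1$.

If none of the $K$ exceptional events occurs, then $b=b_1\cdots b_K$ works for every $\rho$, as we see by taking $b''=b_{i_\rho+1}\cdots b_K$. The proposition follows with $B=B_1\cdots B_K$.
\end{proof}

\end{document}
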